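\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\M}{\mathcal M}\newcommand{\T}{\mathcal T}\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\pr}{\operatorname{pr}}\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hess}{\operatorname{Hess}}\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}

\title[Teichm\"uller theory for cubic surfaces]{The Kobayashi metric of the moduli space of cubic surfaces and quadratic differentials}
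\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Kobayashi metric of the moduli space of smooth cubic surfaces, using linear systems of quadratic differentials on plane quartics. We then prove the analogues of the theorems of Teichm\"uller and Royden and construct a $\GL^+(2,\RR)$-action on the cotangent bundle. The universal cover is an exotic Teichm\"uller space of dimension four, with no holomorphic isometric embedding into a classical one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be the space of marked smooth cubic surfaces, or equivalently of six ordered points of $\PP^2$ in general position, up to projective equivalence. It is a finite cover of the moduli orbifold of smooth cubic surfaces. We write $\T$ for the universal cover and $\Gamma$ for the fundamental group of this orbifold. The \emph{Kobayashi metric} is the largest Finsler metric for which holomorphic maps from the disc $(\DD,|dz|/(1-|z|^2))$ do not increase length. A \emph{complex geodesic} is a holomorphic map from $\DD$ that preserves distance.

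On the Teichm\"uller space $\T_{g,n}$, the Kobayashi metric is dual to the $L^1$-norm on quadratic differentials, and two distinct points lie on a unique complex geodesic. These theorems of Royden \cite{Roy} and Teichm\"uller rest on quasiconformal maps of Riemann surfaces. We address the problem of finding such a theory for varieties of higher dimension, and solve it for cubic surfaces. Allcock, Carlson and Toledo \cite{ACT} identified $\M$ with the complement of a divisor in a ball quotient. The ball metric is incomplete on $\M$ and gives only a lower bound for the Kobayashi metric, which to our knowledge had not been determined.

Let $S=\{f=0\}\subseteq\PP^3$ be a smooth cubic surface with Jacobian ring $R$. Then $T_S\M=R_3$, the Hessian determinant spans $R_4$, and the product $R_1\times R_3\to R_4$ is a perfect pairing. We regard a linear form $\ell$ as a cotangent vector by the rule
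\[
\ell\dot f=\frac{\langle\ell,\dot f\rangle}{96\pi}\,\Hess(f)\quad\text{in }R_4 .
\]
Let $\pr:\Q\to\M$ be the bundle of nonzero cotangent vectors. Each $\ell\in\Q$ cuts out a plane section $E_\ell\subseteq S$. Let $\Q^\circ\subseteq\Q$ be the open set where $E_\ell$ is smooth.

\begin{definition}\label{def:q}
Given $p\in E_\ell$, choose coordinates with $p=(1:0:0:0)$ and write
\[
f=bx_0^2+2cx_0+e,\qquad G=c^2-be,\qquad b,c,e\in\CC[x_1,x_2,x_3].
\]
The plane quartic $C_p=\{G=0\}$ is the branch curve of the projection of $S$ from $p$. In the affine chart $(u:v:t:1)$ we define a quadratic differential on $C_p$ by
\[
q_{\ell,p}=\ell\, b\,\Big(\frac{dt}{G_v}\Big)^2 .
\]
\end{definition}

Replacing $f$ by $\lambda f\circ A$ replaces $\ell$ by $\lambda^3(\det A)^2\,\ell\circ A$ and leaves $q_{\ell,p}$ unchanged. So $q_{\ell,p}$ depends only on the cotangent vector and on $p$. We begin with a formula for the metric.

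\begin{thm}\label{thm:metric}
The area
\[
\|\ell\|=\int_{C_p}|q_{\ell,p}|
\]
does not depend on $p\in E_\ell$ and defines a norm on $T_S^*\M$. The dual norm is the Kobayashi metric of $\M$.
\end{thm}

Teichm\"uller's existence and uniqueness theorems hold for this metric.

\begin{thm}\label{thm:teich}
Any two distinct points of $\T$ are joined by a unique shortest path and lie on a unique complex geodesic, up to reparametrization. The geodesic rays from any $x\in\T$ define a homeomorphism $T^*_x\T\to\T$.
\end{thm}

This gives another proof that $\T$ is contractible \cite{ACT2}. As for curves, the complex geodesics come from a group action.

\begin{thm}\label{thm:action}
There is a continuous action of $\GL^+(2,\RR)$ on $\Q$ whose orbits project to the images of complex geodesics of $\T$. It preserves $\Q^\circ$, where it is linear in period coordinates. The Liouville measure of $\{\|\ell\|\le1\}$ is finite and $\SL(2,\RR)$-invariant. For a dense set of $\ell$, the orbit projects into an algebraic curve in $\M$.
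\end{thm}

The curve $C_p$ varies with $p$, so no single curve computes the norm on $T_S^*\M$. However, every pencil of planes has a base point on $S$, and so gives a pencil of quadratic differentials on one curve. This yields convexity. A symplectic argument shows that the periods of $\sqrt{q_{\ell,p}}$ are independent of $p$ and are local coordinates on $\Q^\circ$; see Proposition \ref{prop:periods}. These coordinates take the place of quasiconformal maps. The corresponding Prym varieties were studied by Casalaina-Martin and Zhang \cite{CMZ}, who relate them to cubic threefolds with an Eckardt point.

Exotic Teichm\"uller spaces of dimension two were found as totally geodesic submanifolds of $\T_{g,n}$ in \cite{MMW,EMMW}, and recently in \cite{AJ,Lam}. This source is now exhausted. Jia \cite{Jia} proved that totally geodesic complex submanifolds of dimension at least three are copies of classical Teichm\"uller spaces, and Apisa and Jia \cite{AJ} completed the classification. The space $\T$ is of a different kind.

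\begin{cor}\label{cor:rigid}
\leavevmode
\begin{enumerate}
\item The complex normed space $T_S^*\M$ determines $S$. Every holomorphic isometry between connected open subsets of $\T$ is the restriction of an element of $\Gamma$. In particular $\operatorname{Aut}(\T)=\Gamma$.
\item There is no holomorphic isometric embedding of $\T$ into any $\T_{g,n}$.
\end{enumerate}
\end{cor}

The automorphisms of the moduli orbifold $\T/\Gamma$ itself were determined by Baldi, Farb, Javanpeykar and Stover \cite{BFJS}.

\section{Linear systems of quadratic differentials and the Kobayashi metric}

We recall some classical facts; see \cite[Chap. 8, 9]{Dol}. The Gauss map of $S$ is finite, and its image $S^\vee$ is a surface of degree $12$. On a line of $S$ the Gauss map has degree two, and its two ramification points are the parabolic points of that line.

Let $\nu\le3$ be the number of lines through $p$. The blow-up of $S$ at $p$ is the minimal resolution of the double plane branched along $C_p$. Its $(-2)$-curves are the strict transforms of these lines, and they are disjoint. Hence the singularities of $C_p$ are $\nu$ nodes, all on the line $b=0$. If $\nu\le2$, then $C_p$ is irreducible and meets this line in twice the pair of points $\{b=c=0\}$. The two points coincide exactly when $p$ is parabolic. If $\nu=3$, then $C_p$ is the union of the line $b=0$ and a smooth cubic.

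Let $X_p$ be the normalization of the nonlinear component of $C_p$. The map $\ell\mapsto q_{\ell,p}$ is a linear injection of $\{\ell:\ell(p)=0\}$ into the quadratic differentials on $X_p$ with at most simple poles. There are no poles if $\ell$ vanishes on all lines through $p$.

\begin{prop}\label{prop:pairing}
Suppose $\ell$ vanishes at $p$ and on all lines through $p$. Consider a deformation of $(S,p)$ with $\nu$ constant and tangent vector $\dot f\in T_S\M$. If the Beltrami differential $\mu$ represents the induced deformation of $X_p$, then
\[
\langle\ell,\dot f\rangle=\int_{X_p}\mu\, q_{\ell,p}.
\]
\end{prop}

\begin{proof}
Keep $p=(1:0:0:0)$ during the deformation, and take $x_1,x_2,x_3$ general. Then $t:X_p\to\PP^1$ has $12-2\nu$ simple ramification points, all with $bx_3\ne0$. Their critical values move with velocity $\dot t=-\dot G/G_t$. Choose a smooth vector field on $\PP^1$ with these values, and represent the deformation by the pullback of its $\bar\partial$-derivative. Stokes' theorem gives
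\begin{equation}\label{eq:stokes}
\int\mu\,q=-\pi\sum\dot t\,\Res\frac{q}{dt}=-\pi\sum\frac{\ell\, b\,\dot G}{G_t^2G_{vv}} .
\end{equation}
Put $D=f_{uu}f_{vv}-f_{uv}^2$. Since $bf=(f_u/2)^2-G$, each ramification point lifts to a solution of
\[
f=f_u=f_v=0,
\]
at which $G_t=-bf_t$, $\dot G=-b\dot f$ and $G_{vv}=-D/2$. The Jacobian of this system is $\pm f_tD$, so these solutions are simple. Each line through $p$ lies in one plane $t=\text{const}$, which is general among the planes containing it. The two nodes of that plane section are further simple solutions, and $\ell$ vanishes at them. We have found $12$ solutions, so by B\'ezout's theorem there are no others, even at infinity. Summing over them,
\[
\int\mu\,q=-2\pi\Lambda(\ell\dot f),\qquad\text{where }\ \Lambda(P)=\sum\frac{P}{f_t^2D}.
\]

The Euler--Jacobi relation \cite[Chap. 5.2]{GH} says that $\sum P/(f_tD)=0$ for polynomials $P$ of degree at most $3$. At the solutions, the four partial derivatives of the form $f$ are $0,0,f_t,-tf_t$. Hence $\Lambda$ vanishes on the quartics of the Jacobian ideal. At the solutions Euler's identity also gives $\Hess(f)=-4f_t^2D$. Thus $\Lambda(\Hess f)=-48$, which proves the formula.
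\end{proof}

Let $\N$ be the space of pairs $(\ell,p)$ with $\ell\in\Q$ and $p\in E_\ell$. Let $\N^\circ$ be the subset where $\ell\in\Q^\circ$ and $\nu=0$. On $\N^\circ$, the zeros of odd order of $q_{\ell,p}$ are the four distinct points of $C_p\cap\{\ell=0\}$. So $\omega=\sqrt{q_{\ell,p}}$ is a holomorphic $1$-form on a double cover $\widehat C$ of genus $7$, and these covers locally form a smooth family.

The anti-invariant part $H$ of $H^1(\widehat C,\CC)$ has dimension $8$. It carries the symplectic and Hermitian forms
\[
\sigma(\alpha,\beta)=\frac i4\int_{\widehat C}\alpha\wedge\beta,\qquad h(\alpha,\beta)=\sigma(\alpha,\bar\beta).
\]
Let $\Phi=[\omega]\in H$ be the local period map, and let $\theta$ be the tautological holomorphic $1$-form on $T^*\M$.

\begin{prop}\label{prop:periods}
The maps $\Phi$ descend to an atlas on $\Q^\circ$ whose transition maps are linear, integral and symplectic. In these coordinates
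\begin{equation}\label{eq:theta}
\theta=\sigma(\Phi,d\Phi),\qquad \int_{C_p}|q_{\ell,p}|=h(\Phi,\Phi).
\end{equation}
\end{prop}

\begin{proof}
The second identity is clear. The $(0,1)$-part of a derivative $\dot\Phi$ is the class of $\mu\omega$, so $\sigma(\Phi,\dot\Phi)=\int_{C_p}\mu\,q$. By Proposition \ref{prop:pairing}, the first identity holds on $\N^\circ$.

Therefore the pullback of $2\sigma$ by $\Phi$ equals the pullback of the symplectic form $d\theta$ by the submersion $\N^\circ\to\Q^\circ$. This $2$-form has rank $8=\dim H$, so $\Phi$ is a submersion. The differentials of the two submersions have the same kernel, namely that of the $2$-form. Thus $\Phi$ descends locally to a chart. The fibers of $\N^\circ\to\Q^\circ$ are punctured smooth cubics, hence connected. So any two charts at a point differ by parallel transport and a sign.
\end{proof}

In particular, the group $\Per(\ell)\subseteq\CC$ of integrals of $\omega$ over closed loops depends only on $\ell\in\Q^\circ$.

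We need an estimate near a node of $C_p$. By the Morse lemma with parameters, the nearby quartics are locally $xy=\tau$, and $q=\kappa(x,y)(dx/x)^2$ with $\kappa$ equal to $\ell b$ times a unit. Here $\tau$ and $\kappa(0,0)$ are holomorphic functions on an open subset of $\N$. Since $b$ vanishes at every node, $\kappa(0,0)$ vanishes wherever $\tau$ does. By the Nullstellensatz, $\tau$ divides a power of $\kappa(0,0)$. Hence $\kappa=O((|x|+|y|)^{2\delta})$ on the curves, for some $\delta>0$. It follows that, uniformly in the parameters,
\begin{equation}\label{eq:neck}
\{|x|,|y|\le r\}\text{ has $|q|$-area }O(r^{2\delta})\text{ and intrinsic diameter }O(r^\delta).
\end{equation}
The same bounds hold for a disc of radius $r$ around a smooth point.

\begin{prop}\label{prop:norm}
The area $\|\ell\|$ is independent of $p$ and continuous on $\Q$. On each $T_S^*\M$ it is a strictly convex norm, of class $C^1$ away from $0$. Moreover:
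\begin{enumerate}
\item It is real analytic on $\Q^\circ$, where its second derivative along the fiber is positive in every direction outside $\RR\ell$.
\item Let $\ell(s)=\ell+s\ell'+\cdots$ be a holomorphic arc in $T^*_S\M\setminus0$ along which the norm is $C^2$. If $p\in S$ is a common zero of $\ell,\ell'$ and $q,q'$ are their differentials, then at $s=0$
\begin{equation}\label{eq:levi}
4\,\partial_s\partial_{\bar s}\|\ell(s)\|\ \ge\ \int_{X_p}\frac{|q'|^2}{|q|}\ \ge\ \frac{\|\ell'\|^2}{\|\ell\|}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:neck} the area is continuous on $\N$. On $\N^\circ$ it is real analytic and independent of $p$, by Proposition \ref{prop:periods}. The map $\N\to\Q$ is flat, hence open, so independence and continuity follow on all of $\Q$.

Any two linear forms $\ell,\ell'$ have a common zero $p\in S$. On their span, the area is therefore the $L^1$-norm of a linear system of quadratic differentials on the connected curve $X_p$. Such a norm is strictly convex and differentiable away from $0$. Thus $\|\cdot\|$ is a strictly convex norm with two-sided derivatives in all directions, and so it is $C^1$.

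Fatou's lemma gives
\[
\liminf_{r\to0}\frac{\|\ell+r\ell'\|+\|\ell-r\ell'\|-2\|\ell\|}{r^2}\ \ge\ \int_{X_p}|q|\,\big(\im(q'/q)\big)^2,
\]
which proves (1). For (2), add the inequalities for $\ell'$ and $i\ell'$. As the norm is $C^1$, the higher terms of the arc contribute $o(r^2)$ to $\sum_{j=0}^3\|\ell(i^jr)\|$. The last inequality of \eqref{eq:levi} is Cauchy--Schwarz.
\end{proof}

Let $F$ be the dual norm on $T\M$. It is continuous and strictly convex. For $\ell\in\Q$, let $\ell^\sharp$ be the unique vector with $F(\ell^\sharp)=1$ and $\langle\ell,\ell^\sharp\rangle=\|\ell\|$. The map $\ell\mapsto\ell^\sharp$ is a bijection of unit spheres, and the differential of the norm at $\ell$ is $\re\langle\,\cdot\,,\ell^\sharp\rangle$.

Period coordinates identify $T_\ell\Q^\circ$ with $H$. Let $V\subseteq H$ be the tangent space to the fiber of $\pr$. It is Lagrangian, and it contains $\Phi$ because $\Phi(a^2\ell)=a\Phi(\ell)$. By \eqref{eq:theta}, the Levi form of the norm is $h$, so \eqref{eq:levi} shows that $h$ is positive definite on $V$. Hence $H=V\oplus\bar V$ is an $h$-orthogonal decomposition. The \emph{Hodge metric} on $\Q^\circ$ is
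\[
|\alpha+\bar\beta|^2=h(\alpha,\alpha)+h(\beta,\beta),\qquad\alpha,\beta\in V.
\]
If $\alpha\in V$ corresponds to $\ell'\in T^*_S\M$, then $d\theta=2\sigma$ gives
\begin{equation}\label{eq:dual}
\langle\ell',d\pr(\eta)\rangle=2\sigma(\alpha,\eta)\qquad\text{for all }\eta\in H.
\end{equation}
For $\eta=\bar\Phi$, the real part of the right side is the derivative of the norm in the direction $\ell'$. Thus
\begin{equation}\label{eq:speed}
d\pr(\bar\Phi)=\ell^\sharp .
\end{equation}

The lower bound for the Kobayashi metric follows Ahlfors' proof of the Schwarz lemma \cite{Ahl}, with a barrier along the dual surface.

\begin{prop}\label{prop:schwarz}
Every holomorphic map $\varphi:\DD\to\M$ satisfies $F(\varphi'(z))\le(1-|z|^2)^{-1}$.
\end{prop}

\begin{proof}
We may assume that $\varphi$ is nonconstant and extends past the closed disc. Let $\Delta(z,\ell)$ be a holomorphic family of equations of the dual surfaces. For $\epsilon>0$ and $\ell\in\Q$ over $\varphi(z)$, put
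\[
U=\log\frac{(1-|z|^2)\,|\langle\ell,\varphi'(z)\rangle|}{\|\ell\|}+\epsilon\log\frac{|\Delta(z,\ell)|}{\|\ell\|^{12}} .
\]
This function on $\DD\times\PP^3$ attains its maximum at a point with $\ell\in\Q^\circ$. Through that point choose a local holomorphic lift $\ell(z)$ of $\varphi$ whose derivative $\Phi'$ lies in $\bar V$ there. At the maximum we then have $\partial\bar\partial\log\|\ell\|=-|\Phi'|^2/\|\ell\|$, so
\[
0\ge\partial\bar\partial U=(1+12\epsilon)\frac{|\Phi'|^2}{\|\ell\|}-\frac1{(1-|z|^2)^2}.
\]
Also $|\langle\ell,\varphi'\rangle|^2=|\sigma(\Phi,\Phi')|^2\le\|\ell\|\,|\Phi'|^2$. Hence the first term of $U$ is nonpositive at the maximum, and $U\le O(\epsilon)$ everywhere. Let $\epsilon\to0$ and use the density of $\Q^\circ$ in each fiber.
\end{proof}

For the upper bound we continue the discs $\Phi+z\bar\Phi$ over all of $\DD$. The next two propositions keep $S$ and $E_\ell$ from degenerating.

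\begin{prop}\label{prop:complete}
The metric $F$ is complete.
\end{prop}

\begin{proof}
The planes through a line $m\subseteq S$ cut out a pencil of conics with five singular members. This defines a map $\lambda_m:\M\to\M_{0,5}$. Take $m=\{x_2=x_3=0\}$ and a general point $p\in m$. Then $f(u,v,t)$ is a conic in $(u,v)$, whose determinant $P(t)$ is a quintic. The polynomial $G$ is quadratic in $v$, with discriminant $-4bP$. So for $\ell$ vanishing on $m$,
\[
q_{\ell,p}=t^*\phi,\qquad \phi=-\frac{\ell(t)\,dt^2}{4P(t)},
\]
where $t:X_p\to\PP^1$ has degree two. Every cotangent vector of $\M_{0,5}$ is such a $\phi$. Proposition \ref{prop:pairing} and the first equality of \eqref{eq:stokes} give $\lambda_m^*(2\phi)=\ell$, and clearly $\|\ell\|=\int_{\PP^1}|2\phi|$. Thus $\lambda_m$ is $1$-Lipschitz from $F$ to the Teichm\"uller metric, which is complete.

It remains to see that $(\lambda_m)_m:\M\to\M_{0,5}^{27}$ is proper; compare \cite{Nar}. If $S$ is the blow-up of $P_1,\dots,P_6$, then for each $i$ one of the $\lambda_m$ records the five lines $P_iP_j$. Suppose that all $\lambda_m$ converge along a sequence, and normalize $P_1,\dots,P_4$. The projections from $P_1$ and $P_2$ show that the six points converge to distinct points. The six projections then show that no three limit points are collinear. The same holds after the Cremona transformation centered at $P_1,P_2,P_3$, which only changes the marking. So the limit points do not lie on a conic.
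\end{proof}

\begin{prop}\label{prop:short}
If $\ell_n\in\Q^\circ$ converges to $\ell\in\Q\setminus\Q^\circ$, then there are nonzero $w_n\in\Per(\ell_n)$ with $w_n\to0$.
\end{prop}

\begin{proof}
Let $p$ be a general point of a component of $E_\ell$. Let $y$ be a singular point of $E_\ell$, and $\bar y\in C_p$ its projection. If $b(\bar y)\neq0$, then $C_p$ is smooth at $\bar y$ and tangent to the line $\ell=0$. If $b(\bar y)=0$, then the line $py$ is tangent to $S$ at two points, so it lies in $S$. In that case $\bar y$ is a node. As $p$ is general on this line, $b=0$ meets $C_p$ at $\bar y$ with multiplicity $2$. In both cases, $\ell=0$ meets $C_p$ at $\bar y$ with finite multiplicity $k\ge2$.

Choose $(\ell_n,p_n)\in\N^\circ$ converging to $(\ell,p)$. Fix a small $r$ and let $N_n\subseteq C_{p_n}$ be the disc or annulus of radius $r$ around $\bar y$, as in \eqref{eq:neck}. For large $n$ its double cover $\widehat N_n$ has $k$ branch points and diameter $O(r^\delta)$. So the homology of $\widehat N_n$ is generated by loops of length $O(r^\delta)$. Since $r$ is arbitrary, it suffices to show that $\omega_n$ is not exact on $\widehat N_n$ for large $n$.

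Otherwise, along a subsequence, $\omega_n$ has an anti-invariant primitive. Its square is a holomorphic function $W_n$ on $N_n$ that vanishes to order at least $3$ at each branch point. Apply \eqref{eq:neck} with smaller radii. It shows that on $\partial N_n$ the functions $W_n$ converge to
\[
W=\Big(\int_{\bar y}\sqrt{q_{\ell,p}}\Big)^2 .
\]
At a smooth point, $q_{\ell,p}$ has order $k$ and $W$ has order $k+2$. At a node, $W$ has the same order as $\ell b$ on each branch, and these orders add up to $k+2$. By the argument principle, $W_n$ has $k+2$ zeros for large $n$. Thus $3k\le k+2$, contradicting $k\ge2$.
\end{proof}

We call a holomorphic map $\psi:\DD\to\Q$ an \emph{extremal disc} if, with $\varphi=\pr\circ\psi$,
\begin{equation}\label{eq:extremal}
\|\psi(z)\|=(1-|z|^2)\|\psi(0)\|,\qquad\langle\psi(z),\varphi'(z)\rangle=\|\psi(0)\| .
\end{equation}
By Proposition \ref{prop:schwarz} this forces
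\begin{equation}\label{eq:velocity}
\varphi'(z)=\psi(z)^\sharp/(1-|z|^2).
\end{equation}
Note that $T^*\M$ is an open subset of $\CC^8$. By Proposition \ref{prop:complete} and Montel's theorem, the extremal discs with center in a compact subset of $\Q$ form a compact family.

\begin{proof}[Proof of Theorem \ref{thm:metric}]
We show that every $\ell\in\Q$ is the center of an extremal disc. By \eqref{eq:velocity} the Kobayashi metric is then at most $F$, and Propositions \ref{prop:norm} and \ref{prop:schwarz} give the rest.

For $\ell\in\Q^\circ$ with period $\Phi_0$, define $\psi_\ell$ near $0$ by
\[
\Phi(\psi_\ell(z))=\Phi_0+z\bar\Phi_0 .
\]
It satisfies \eqref{eq:extremal}, by \eqref{eq:theta}. It solves the differential equation $\Phi'=(\bar\Phi-\bar z\Phi)/(1-|z|^2)$, which is globally defined on $\Q^\circ$. By \eqref{eq:speed}, its projection has speed $(1-|z|^2)^{-1}$.

Suppose first that $\Per(\ell)\subseteq\mathbb Q(i)$, so that $\Per(\ell)$ is a lattice. Continue $\psi_\ell$ along a compact smooth path in $\DD$. By Proposition \ref{prop:complete} and \eqref{eq:extremal}, the solution stays in a compact subset of $\Q$. Its periods are the numbers $w+z\bar w$ with $w\in\Per(\ell)$, so the nonzero ones stay away from $0$. By Proposition \ref{prop:short} the solution stays in a compact subset of $\Q^\circ$, and so it exists along the whole path. Thus $\psi_\ell$ extends to an extremal disc in $\Q^\circ$.

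Such $\ell$ are dense in $\Q$, so compactness gives an extremal disc with any prescribed center.
\end{proof}

\section{Complex geodesics}

By Hurwitz's theorem, a limit of discs in $\Q^\circ$ lies either in $\Q^\circ$ or in the divisor $\Q\setminus\Q^\circ$. The last proof therefore shows that $\psi_\ell:\DD\to\Q^\circ$ exists for every $\ell\in\Q^\circ$ and depends continuously on $\ell$. An element $g\in\GL^+(2,\RR)$ has the form $w\mapsto a(w+z\bar w)$ with $a\in\CC^*$ and $z\in\DD$. We set
\[
g\cdot\ell=a^2\psi_\ell(z).
\]
Near the identity this is the linear action on periods. By analytic continuation it is an action on $\Q^\circ$. We now extend it to the tangent planes.

\begin{prop}\label{prop:extend}
The map $\ell\mapsto\psi_\ell$ extends continuously to $\Q$.
\end{prop}

\begin{proof}
Let $\B\subseteq\N$ consist of the pairs $(\ell,p)$ such that $\ell=0$ is the tangent plane at $p$. It is finite over $\Q\setminus\Q^\circ$. On $\B$ the form $\ell$ is a multiple of $b$, so $q_{\ell,p}=\omega^2$ for a holomorphic $1$-form $\omega$ on $X_p$.

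\emph{Step 1: the usual action on translation surfaces preserves $\B$.} Deform $(X_p,\omega)$, with the preimages of the nodes marked, and reglue the nodes. If $\nu=3$, the result is again a plane cubic with a transverse line. If $\nu\le2$, it is an irreducible stable curve of genus $3$. It is not hyperelliptic. Indeed, a hyperelliptic involution negates $\omega$, so it commutes with the deformation and would exist on $C_p$.

In each case we obtain a nodal plane quartic $G=0$, and the deformed $1$-form cuts out a line $b=0$ through all its nodes. The orders of vanishing are unchanged, so $G$ restricts to a square on this line. Write $G=c^2-be$ and $f=bx_0^2+2cx_0+e$. A singular point of $f$ with $b\neq0$ would give a singular point of $G$ off the line. One with $b=0$ would give a singular point of $G$ with quadratic part $(dc+x_0\,db)^2$, which is not a node. So $f$ is smooth, and we have inverted Definition \ref{def:q}.

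\emph{Step 2: strata.} Stratify $\B$ by $\nu$ and by whether $p$ is parabolic. By Step 1, each stratum $\Sigma$ is invariant and is locally a stratum of marked translation surfaces. Put $\Phi=[\omega]\in H^1(X_p,\CC)$ and $\sigma(\alpha,\beta)=\frac i2\int_{X_p}\alpha\wedge\beta$. By Proposition \ref{prop:pairing}, the identities \eqref{eq:theta} hold on $\Sigma$. Hence the discs $\omega+z\bar\omega$ project to extremal discs in $\Q$. We call them \emph{standard}.

The map $\Sigma\to\M$ has constant rank and $\Sigma\to\Q$ is an immersion. If $p$ is not parabolic, this holds because the Gauss map is an immersion at $p$. If $p$ is parabolic and $\nu=0$, then the tangent section has an ordinary cusp at $p$. The parabolic curve is then smooth and transverse to the kernel of the differential of the Gauss map. In the remaining cases $p$ is one of the two parabolic points of a line, so it is locally a holomorphic function of $S$.

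\emph{Step 3: every extremal disc $\psi$ in $\Q\setminus\Q^\circ$ is standard.} Over some small open disc, $\psi$ lifts to a holomorphic map $\tilde\psi$ into a stratum $\Sigma$. For $z_1$ in that disc, let $\chi$ be the standard disc with $\chi(z_1)=\tilde\psi(z_1)$. Put $\xi=\tilde\psi'(z_1)-\chi'(z_1)$.

By \eqref{eq:velocity}, $\xi$ projects to zero in $T\M$. So $\theta(\xi)=0$, that is, $h(d\Phi(\xi),\bar\Phi)=0$. The norm is the same function of $z$ on both discs. Comparing first derivatives gives $h(d\Phi(\xi),\Phi)=0$. Since $d\Phi(\chi')$ lies in the span of $\Phi$ and $\bar\Phi$, comparing Laplacians gives
\[
h(d\Phi(\xi),d\Phi(\xi))=0 .
\]
By Step 2 there is an arc tangent to $\xi$ in a fiber of $\Sigma\to\M$. Applying \eqref{eq:levi} to this arc shows that $\xi$ maps to zero in $T\Q$. Hence $\xi=0$. As $z_1$ was arbitrary, $\tilde\psi$ solves the differential equation of the standard discs on $\Sigma$. So $\psi$ agrees with a standard disc on an open set, and therefore on $\DD$.

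Finally, fix $\ell\in\Q\setminus\Q^\circ$ and consider the set of limits of $\psi_{\ell'}$ as $\ell'\to\ell$ in $\Q^\circ$. It is finite, by Step 3 and the finiteness of $\B\to\Q$. Small balls around $\ell$ meet $\Q^\circ$ in connected sets, so it is also a nested intersection of nonempty compact connected sets. It is therefore a single point.
\end{proof}

Thus the action extends continuously to $\Q$, and it lifts to $T^*\T\setminus0$. Let $g_s$ be the flow $\Phi\mapsto e^s\re\Phi+ie^{-s}\im\Phi$. By \eqref{eq:velocity}, the path $s\mapsto\pr(g_s\ell)$ has velocity $(g_s\ell)^\sharp$.

By \eqref{eq:theta}, the Liouville measure is Lebesgue measure in period coordinates. So $\SL(2,\RR)$ preserves both this measure and the norm. On the punctured polydiscs of a normal crossings compactification of $\M$, the Kobayashi metric is at most the product Poincar\'e metric. The latter has finite volume near the boundary. Hence $\{\|\ell\|\le1\}$ has finite measure, and by Poincar\'e recurrence the forward recurrent points of $g_s$ are dense in $\Q^\circ$.

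To show that flow lines minimize length, we construct an analogue of the extremal length functions of Hubbard--Masur \cite{HM} and Kerckhoff \cite{Ker}. The contraction estimate is modeled on Forni's \cite{For}.

\begin{prop}\label{prop:min}
For every $\ell$, the path $s\mapsto\pr(g_s\ell)$ is an isometric embedding of $\RR$ in $\T$.
\end{prop}

\begin{proof}
By continuity we may assume that $\ell$ is recurrent in $\Q^\circ$.

\emph{Step 1: contraction.} Let $\xi=\alpha+\bar\alpha$ be a nonzero flat real class, with $\alpha\in V$ corresponding to $\ell'$. Along the flow $\dot{\bar\alpha}=-\dot\alpha$, so
\[
\tfrac d{ds}h(\alpha,\alpha)=2\re\sigma(\dot\alpha,\alpha).
\]
Since $V$ is a holomorphic Lagrangian subbundle, $\sigma(\dot\alpha,\alpha)$ depends only on the value of $\alpha$ at the point. Extend $\alpha$ to a holomorphic vertical vector field that is constant on each cotangent space. Extend the velocity $\bar\Phi$ to a holomorphic field $\eta$ that projects to a field on $\M$. Then $[\eta,\alpha]$ is vertical, and $\sigma(\eta,\alpha)$ is constant on fibers by \eqref{eq:dual}. For the flat connection of the period coordinates we get
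\[
\sigma(\nabla_\eta\alpha,\alpha)=\sigma(\nabla_\alpha\eta,\alpha)=\sigma(\nabla_\alpha\alpha,\bar\Phi)=\partial_w^2\|\ell+w\ell'\|\,\big|_{w=0}.
\]
Therefore
\[
\Big|\frac d{ds}\log|\xi|\Big|\le\frac{\big|\partial_w^2\|\ell+w\ell'\|\big|}{\partial_w\partial_{\bar w}\|\ell+w\ell'\|}\bigg|_{w=0}\le1 .
\]
By Proposition \ref{prop:norm}(1), the last inequality is strict unless $\alpha\in\CC\Phi$.

Call a path \emph{stable} if $\re\Phi$ and the norm are constant on it. Its tangent vectors are the $i\xi$ with $\sigma(\re\Phi,\xi)=0$, and $g_s$ sends $i\xi$ to $ie^{-s}\xi$. If $\alpha\in\CC\Phi$, then $\xi$ is a multiple of $\re\Phi$, and the length of $ie^{-s}\xi$ decays like $e^{-2s}$. So in all cases the flow strictly contracts stable vectors in the Hodge metric, uniformly on compact subsets of $\Q^\circ$.

\emph{Step 2: a stable path $\gamma:[0,1)\to\Q^\circ$ that starts at $\ell$ and has finite Hodge length converges in $\Q^\circ$.} Choose $\epsilon$ so that the closed Hodge ball of radius $2\epsilon$ around $\ell$ is compact. The length $L(s)$ of $g_s\gamma$ is nonincreasing. Whenever $g_s\ell$ is within $\epsilon$ of $\ell$ and $L(s)\ge\epsilon$, Step 1 bounds $L(s)-L(s+1)$ below by a positive constant. By recurrence, there is a time at which $g_s\ell$ is within $\epsilon$ of $\ell$ and $L(s)<\epsilon$. Then $g_s\gamma$ lies in the compact ball and converges. Now apply $g_{-s}$.

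\emph{Step 3: a global section.} Lift $\ell$ to $T^*\T$, and let $W$ be the leaf through $\ell$ of the foliation $\re\Phi=\text{const}$. Since $V$ contains no nonzero imaginary vector, $W\to\T$ is a local diffeomorphism. A tangent vector of $W$ has the form $\eta=\alpha-\bar\alpha$, so \eqref{eq:theta} gives
\begin{equation}\label{eq:gardiner}
d\|\cdot\|=-2\re\theta\quad\text{on }W.
\end{equation}
At a point $\ell_1\in W$, with $\alpha$ corresponding to $\ell'$, formulas \eqref{eq:dual} and \eqref{eq:levi} give
\[
|\eta|^2=2h(\alpha,\alpha)\le\|\ell'\|\,F(d\pr\eta),\qquad\|\ell'\|^2\le2\|\ell_1\|\,|\eta|^2 .
\]
Hence $|\eta|^2\le2\|\ell_1\|\,F(d\pr\eta)^2$.

Let $\gamma:[0,1)\to W$ start at $\ell$ and lift a smooth path $[0,1]\to\T$. By these estimates, $a=\|\gamma\|/\|\ell\|$ has Lipschitz logarithm and $\gamma$ has finite Hodge length. The path $\operatorname{diag}(1,1/a)\cdot\gamma$ is stable. It also has finite length, since by Step 1 bounded diagonal matrices distort the Hodge metric by a bounded factor. By Step 2 it converges, and so does $\gamma$. Thus every smooth path from $\pr(\ell)$ lifts to $W$. Hence $W\to\T$ is a covering, and so a diffeomorphism.

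By \eqref{eq:gardiner}, the function $-\frac12\log\|\cdot\|$ on $W\cong\T$ is $1$-Lipschitz. The path $\re\Phi+ie^{-2s}\im\Phi$ lies in $W$ and projects to $\pr(g_s\ell)$. The function grows along it with unit speed, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
The map $\pr\circ\psi_\ell$ sends every hyperbolic geodesic of $\DD$ to the projection of a flow line. By Proposition \ref{prop:min}, its lift to $\T$ is a complex geodesic. Only the last assertion of the theorem remains.

Let $Z_d$ be the set of $\ell\in\Q^\circ$ such that, for some $p$, the form $\omega$ is pulled back from an elliptic curve by a map of degree $d$. This set is constructible. In period coordinates it lies in countably many complex $2$-planes, so $\dim Z_d\le2$. It is $\CC^*$-invariant, so $\dim\pr(Z_d)\le1$. If $\Per(\ell)$ is a lattice, the whole orbit of $\ell$ lies in $Z_d$, where $d=2\|\ell\|/\operatorname{area}(\CC/\Per(\ell))$. Such $\ell$ are dense.
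\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:teich}]
Define $\exp:T_x^*\T\to\T$ by $\exp(s\ell)=\pr(g_s\ell)$ for $\|\ell\|=1$ and $s\ge0$. It is continuous, and it is proper by Proposition \ref{prop:min}.

Suppose $\exp(s\ell)=\exp(s'\ell')$ with $s>0$. Then $s=s'$. Following the first ray up to time $s$ and the second one afterwards gives a shortest path. Since $F$ is strictly convex, a shortest path has no corner. So $(g_s\ell)^\sharp=(g_s\ell')^\sharp$, and hence $\ell=\ell'$. Thus $\exp$ is injective. By invariance of domain it is a homeomorphism.

In particular, any two points $x,y$ are joined by a flow segment, which lies on a complex geodesic. If $x'$ lies on a shortest path from $x$ to $y$, then the flow segments $xx'$ and $x'y$ meet without a corner. So they form a single flow segment, and the shortest path is unique. A complex geodesic through $x$ and $y$ contains this path, and is determined by it by the identity theorem.
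\end{proof}

\subsection*{Recovering the cubic surface from the norm}
As in Royden's argument for curves \cite{Roy}, we look at the points where the norm fails to be smooth.

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Let $\ell$ define the tangent plane at a general point $y\in S$, and let $p\in E_\ell$ be general. Take $\ell'$ vanishing at $p$ but not at $y$. At the projection of $y$, the differential $q$ has a double zero and $q'$ does not vanish. So $\int|q'|^2/|q|=\infty$, and by \eqref{eq:levi} the norm is not $C^2$ near $\ell$. Together with Proposition \ref{prop:norm}(1), this shows that the locus in $\PP(T^*_S\M)$ where the norm is not locally $C^2$ is exactly $S^\vee$. By biduality the norm determines $S$.

A local holomorphic isometry of $\T$ therefore moves each point within its $\Gamma$-orbit. As $\Gamma$ is countable, Baire's theorem and the identity theorem prove (1).

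For (2), suppose that there is such an embedding. By Theorem \ref{thm:teich} its image is totally geodesic. A totally geodesic complex submanifold of dimension at least two projects to a totally geodesic subvariety $M\subseteq\M_{g,n}$ \cite[Thm. 1.1]{Wri}. At a regular point $X\in M$, the quadratic differentials whose geodesics lie in $M$ form a linear subspace $L$, and restriction $L\to T_X^*M$ is an isometric isomorphism. This is \cite[Prop. 2.1 and its proof]{Ben}, which builds on \cite[Prop. 3.1]{BS}. So some $T_S^*\M$ is isometric to a linear system $L$ on a single curve, with the $L^1$-norm.

Removing the base locus of $L$ gives a map $X\to\PP^3$. Suppose that the moving part of $q\in L$ is reduced and avoids the base points and the marked points. Then the zeros vary without collisions near $q$, so the norm is smooth there. All other $q$ lie in the dual variety of the image of $X$ or in one of finitely many planes. Hence $S^\vee$ is dual to a curve or to a point, contradicting biduality.
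\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:extend} shows that the action on tangent planes is classical. For a general tangent plane it is the usual action on abelian differentials of genus three with two double zeros and odd spin. We do not know whether all orbit closures in $\Q^\circ$ are linear in period coordinates, or whether $\T$ is biholomorphic to a bounded domain.
\end{remark}

\end{document}
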